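\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,scale={0.74,0.78}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\mathrm P}
\newcommand{\e}{\mathrm E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\ind}{\mathbf 1}
\newcommand{\rc}{\mathrm c}
\newcommand{\dd}{\mathrm d}
\newcommand{\f}{\mathrm F}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf STEP #1.}}

\begin{document}

\title[The Critical Curve at the Onset of Disorder Relevance]
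{The Critical Curve of the Random Pinning Model at the Onset of Disorder Relevance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the pinning model with Gaussian disorder and return exponent
$\alpha\in(0,\frac12)$. Its quenched and annealed critical curves coincide up to a
positive coupling $\beta_c$, and we determine how they separate. If $\beta_c$ exceeds
the second moment threshold $\beta_2$, as it does for every $\alpha<\frac25$, the gap
is $\exp(-(\beta-\beta_c)^{-1/2+o(1)})$. This is an essential singularity of
Kosterlitz--Thouless type, whose exponent does not depend on $\alpha$.
If $\beta_c=\beta_2$, the gap is $(\beta-\beta_c)^{\alpha/(1-2\alpha)+o(1)}$.
\end{abstract}

\keywords{Pinning Model, Critical Curve, Essential Singularity, Fractional Moments, Coarse Graining}
\subjclass[2020]{Primary: 82B44; Secondary: 82D60, 60K35}

\maketitle

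\section{Introduction}

The random pinning model describes a polymer that collects random rewards when it
touches a defect line. It is one of the few systems in which the effect of disorder on
a phase transition can be analyzed in detail \cite{G}. This effect is usually measured
by the gap between the quenched and annealed critical points, and it depends on the tail
exponent $\alpha$ of the excursions away from the line.
\begin{itemize}
\item For $\alpha\ge\frac12$ any amount of disorder opens a gap. The two critical
curves separate at zero coupling, and sharp asymptotics are available
\cite{BCPSZ,CTT,BL}.
\item For $0<\alpha<\frac12$ weak disorder opens no gap, while strong Gaussian disorder
does. The curves separate at a positive coupling, whose value is in general unknown.
\end{itemize}
Here we find the law of this separation in the second case, where there is no small
parameter to expand in.

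\subsection{Review of the model}

Let $\tau=\{\tau_n\}_{n\ge0}$ be a non-terminating renewal process with $\tau_0=0$,
law $\p$ and expectation $\e$. We assume that $K(n):=\p(\tau_1=n)>0$ for all $n\in\N$, and
\begin{equation}\label{eq:ass}
 K(n)\sim c_K\,n^{-(1+\alpha)}\quad\text{as }n\to\infty,\qquad c_K>0,\quad
 \alpha\in(0,\tfrac12).
\end{equation}
The disorder $\{\omega_n\}_{n\ge1}$ is a sequence of independent standard Gaussian
variables, with law $\bbP$ and expectation $\bbE$. For $\beta\ge0$ and $h\in\mathbb R$,
the constrained partition function and the quenched free energy are
\[
 Z^{\rc}_{N,\beta,h}:=\e\Big[e^{\sum_{n=1}^N(\beta\omega_n-\beta^2/2+h)\ind_{\{n\in\tau\}}}
 \ind_{\{N\in\tau\}}\Big],\qquad
 \f(\beta,h):=\lim_{N\to\infty}\frac1N\,\bbE\log Z^{\rc}_{N,\beta,h}.
\]
The limit exists, is nonnegative, and also holds almost surely without $\bbE$ \cite{G}.
The critical curve is
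\[
 h_c(\beta):=\sup\{h:\ \f(\beta,h)=0\}.
\]
With this normalization the annealed critical point is $0$, so $h_c(\beta)\ge0$ is the
gap between the two critical points. We set
\[
 \beta_c:=\sup\{\beta:\ h_c(\beta)=0\}.
\]
It is known that $\beta_c>0$ \cite{A,T1,L1,CdH} and that $\beta_c<\infty$ \cite{T2}.

The free partition function at the annealed critical point,
\[
 W_N:=\e\Big[e^{\sum_{n=1}^N(\beta\omega_n-\beta^2/2)\ind_{\{n\in\tau\}}}\Big],
\]
is a martingale with mean one. Write $u(n):=\p(n\in\tau)$. Then $W_N$ is bounded in
$L^2$ exactly for $\beta<\beta_2$, where $\beta_2>0$ is defined by
\begin{equation}\label{eq:beta2}
 (e^{\beta_2^2}-1)\sum_{n\ge1}u(n)^2=1 .
\end{equation}

\subsection{The main results}

When $\alpha\ge\frac12$ one has $\beta_c=0$. For $\alpha>1$, Berger, Caravenna, Poisat,
Sun and Zygouras \cite{BCPSZ} proved that
$h_c(\beta)\sim\frac{\alpha}{1+\alpha}\frac{\beta^2}{2\e[\tau_1]}$.
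For $\alpha\in(\frac12,1)$, Caravenna, Toninelli and Torri \cite{CTT} proved that
$h_c(\beta)\sim C\beta^{2\alpha/(2\alpha-1)}$, sharpening \cite{DGLT,AZ}.
For $\alpha=\frac12$, Berger and Lacoin \cite{BL} proved that
$\log h_c(\beta)\sim-C/\beta^2$, sharpening \cite{GLT}.
For $\alpha<\frac12$ we know of no earlier determination of the rate at which
$h_c(\beta)$ vanishes. Our main result gives it for every renewal
satisfying \eqref{eq:ass}.

\begin{theorem}\label{th:main}
We have $\beta_c\ge\beta_2$, and $h_c(\beta)=0$ if and only if $\beta\le\beta_c$.
As $\beta\downarrow\beta_c$:
\begin{itemize}
\item[(i)] if $\beta_c>\beta_2$, then
\begin{equation}\label{eq:KT}
 h_c(\beta)=\exp\big(-(\beta-\beta_c)^{-\frac12+o(1)}\big);
\end{equation}
\item[(ii)] if $\beta_c=\beta_2$, then
\begin{equation}\label{eq:power}
 h_c(\beta)=(\beta-\beta_c)^{\frac{\alpha}{1-2\alpha}+o(1)}.
\end{equation}
\end{itemize}
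Case {\rm(i)} holds for every $K$ when $\alpha<\frac25$, and for some $K$ for each
$\alpha<\frac12$.
\end{theorem}

In case (i) the transition is governed by the moment of order
\[
 p:=\frac1{1-\alpha}\in(1,2),
\]
and the exponent $\frac12$ can also be seen from below $\beta_c$. Let
$p^*(\beta):=\sup\{q:\ \sup_N\bbE[W_N^q]<\infty\}$.

\begin{theorem}\label{th:mom}
Assume $\beta_c>\beta_2$. At $\beta=\beta_c$ the martingale $W_N$ is bounded in $L^q$
for every $q<p$, and $\bbE[W_N^p]\asymp\log N$. Moreover
\[
 p^*(\beta)=p+(\beta_c-\beta)^{\frac12+o(1)}\qquad\text{as }\beta\uparrow\beta_c.
\]
\end{theorem}

The closest earlier results concern the weak to strong disorder transition of the
directed polymer in dimension $d\ge3$, where $1+\frac2d$ plays the role of $p$.
Lacoin \cite{L2} proved that this transition is of infinite order. Junk and Lacoin
\cite{JL3} showed that, for Gaussian disorder, the modulus of the free energy at
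distance $\delta$ from the critical point lies between $\exp(-\delta^{-1+o(1)})$ and
$\exp(-\delta^{-1/3+o(1)})$. They leave the value of the exponent open. They conjecture
that the same exponent governs $p^*(\beta)$, and that the critical moment grows like
$\log N$. Theorems~\ref{th:main} and~\ref{th:mom} answer the three corresponding
questions for the pinning model. We make no claim about the directed polymer.

\begin{remark}\rm
A singularity of the form \eqref{eq:KT} was predicted for the free energy
$\f(\beta,h)$, as $h\downarrow h_c(\beta)$ at fixed strong disorder \cite{TC,DR}, and
it was proved for the hierarchical toy model of Derrida and Retaux in \cite{CDDHLS}.
Theorem~\ref{th:main} is about a different transition: the one from irrelevant to
relevant disorder, along the critical curve.
\end{remark}

\begin{remark}\rm
The value $\frac25$ is not new. It is the case $\tilde\alpha=\alpha$ of the condition
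$\alpha+\frac32\tilde\alpha<1$ that Alexander and Berger \cite{AB} found for pinning on
a quenched renewal, a model linked to $W_N$ by Birkner's size-biasing argument
\cite{Bi}. We give a short direct proof that $\beta_c>\beta_2$ in this range. For
$\alpha\in[\frac25,\frac12)$ we do not decide here whether, and for which $K$, case (ii)
occurs. The Gaussian law of the disorder is essential in Lemma~\ref{lem:convex}, and
the pure power in \eqref{eq:ass} is essential in Section~\ref{sec:flow}.
\end{remark}

\subsection{Organization and main ideas}

Section~\ref{sec:mom} collects estimates on partition functions at $h=0$.
Section~\ref{sec:curve} shows that $h_c(\beta)$ is roughly $L^{-\alpha}$, where $L$ is
the length at which moments of order slightly above $1$ start to grow exponentially.
Section~\ref{sec:cg} sets up a coarse graining. Case (ii) of Theorem~\ref{th:main} is
proved in Section~\ref{sec:power}, and case (i) in Sections~\ref{sec:flow}
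and~\ref{sec:end}.

Let us describe case (i) heuristically. Let $1+X_L$ be the partition function of a
block of length $L$, for a renewal that is stationary in the block. Near $\beta_c$ the
variable $X_L$ is usually small, and its $p$-th moment $\chi$ comes from rare, very
attractive clusters. Two clusters that are $j$ blocks apart act as one, with their
strengths multiplied together and by a factor of order $j^{-1/p}$. In the $p$-th moment
this produces $\sum_j1/j$, so all logarithmic scales count equally. Let
$H\approx\bbE[|X_L|^p\log_+|X_L|^p]$ and $w=\bbE[W_L^p]$. We show that, for an explicit
$\kappa>0$,
\[
 \frac{\dd w}{\dd\log L}\approx\kappa\chi w,\qquad
 \frac{\dd J}{\dd\log L}\approx2\kappa\chi J,\qquad J:=2\kappa H-1,\qquad
 w\chi\asymp H .
\]
Hence $J/w^2$ is almost conserved, and $w\asymp\log L$ as long as $J$ is small. An
initial value $J=\delta$ therefore reaches order one when $\log L\asymp\delta^{-1/2}$.
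This conservation law is the analogue of the exact identity of Collet, Eckmann, Glaser
and Martin \cite{CEGM} for the recursion studied in \cite{DR,CDDHLS}.

Two further steps are needed, since $\beta_c$ is not explicit. First, we prove that the
model at $\beta_c$ does enter the regime where these equations hold. Second, we must
compare $\delta$ with $\beta-\beta_c$, although our errors are far larger than either.
For this we choose $J$ to be exactly convex in $\beta^2$ on every scale, and we use the
convexity on both sides of $\beta_c$.

Several tools are borrowed. The stopping arguments of Section~\ref{sec:mom} and the
size-biased trials of Section~\ref{sec:curve} are adapted from Junk \cite{J} and Junk
and Lacoin \cite{JL1,JL2}. The idea of Lemma~\ref{lem:loc} goes back to Carmona and Hu
\cite{CH}; see also \cite{JL1}. The fractional moment recursion is that of \cite{DGLT},
and the rare stretch strategy is classical \cite{G}. Gaussian convexity is also used in
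\cite{JL3}, and the exponent $1/(1-\alpha)$ appears for heavy-tailed disorder in \cite{LS}.

Throughout we use the parameter $b:=\beta^2$, and $b_2:=\beta_2^2$. We put
$\bar p:=(p+2)/2$, and $\|\cdot\|_q$ is the norm of $L^q(\bbP)$. Positive constants
$c,C$ may change from line to line. They depend on $K$, and they are uniform for $b$ in
compact subsets of $(0,\infty)$ and $q$ in compact subsets of $(1,2)$.

\section{On the Partition Function: Moment Estimates}\label{sec:mom}

\subsection{Martingales}

Let $\bar K(n):=\p(\tau_1>n)$ and $m_L:=\sum_{n=0}^{L-1}\bar K(n)$. By \eqref{eq:ass}
and Doney's renewal theorem \cite[Theorem B]{D},
\begin{equation}\label{eq:u}
 u(n)\sim c_u\,n^{-1/p},\qquad m_L\sim c_m\,L^{1/p},
\end{equation}
for some $c_u,c_m>0$. We set $\kappa:=(c_uc_m)^p$.

Write $\zeta_t:=e^{\beta\omega_t-b/2}$, $\xi_t:=\zeta_t-1$ and
$\sigma^2:=\bbE[\xi_t^2]=e^b-1$. Under $\p_\mu$, let the first point of $\tau$ in $\N$
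have law $\mu$, and define
\[
 M_L:=\e_\mu\Big[\prod_{t\in\tau\cap(0,L]}\zeta_t\Big],\qquad
 Z_t:=\e_\mu\Big[\prod_{s\in\tau\cap(0,t)}\zeta_s\ \ind_{\{t\in\tau\}}\Big].
\]
Expanding the products gives
\begin{equation}\label{eq:mild}
 M_L=1+\sum_{t\le L}Z_t\xi_t,\qquad
 Z_t=\p_\mu(t\in\tau)+\sum_{s<t}Z_s\xi_s\,u(t-s).
\end{equation}
We use two choices of $\mu$.
\begin{itemize}
\item If $\mu=K$, then $M_L=W_L$ and $Z_t\zeta_t=Z^\rc_{t,\beta,0}=:Z^\rc_t$. We write
$W_{s,t}$ for $W_{t-s}$ in the environment shifted by $s$.
\item If $\mu=\mu_L$, where $\mu_L(j):=\bar K(j-1)/m_L$ for $1\le j\le L$, then
$\p_\mu(t\in\tau)=1/m_L$ for $1\le t\le L$. Hence $M_L=1+X_L$, with
\begin{equation}\label{eq:X}
 X_L:=\frac1{m_L}\sum_{\emptyset\ne I\subset(0,L]}u(I)\prod_{t\in I}\xi_t
 =\frac1{m_L}\sum_{t=1}^L\xi_tW_{t,L}.
\end{equation}
Here $u(I)$ is the product of $u$ over the gaps between consecutive points of $I$.
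\end{itemize}

We realize $\omega_1,\omega_2,\dots$ as the unit increments of a Brownian motion with
filtration $(\cF_t)_{t\ge0}$. Then $M$ extends to a continuous martingale. We put
$M_L^*:=\sup_{t\in[0,L]}M_t$ and $Z^*_L:=\max_{1\le t\le L}Z_t$.

For $\mu=K$ and integers $t\ge2k\ge2$ we have
\begin{equation}\label{eq:cond}
 c\,u(t)W_k\le\bbE[Z_t\,|\,\cF_k]\le C\,u(t)W_k .
\end{equation}
Indeed, if $i$ is the last renewal up to $k$, the conditional probability of
$\{t\in\tau\}$ is $\sum_{k<v\le t}K(v-i)u(t-v)/\bar K(k-i)$. The terms $v\le2k$ give at
least $cu(t)$, the terms $v\le3t/4$ at most $Cu(t)$, and the terms $v>3t/4$ at most
$Ct^{-1-\alpha}t^{\alpha}t^{\alpha}\le Cu(t)$.

We need three inequalities for martingale differences $d_i$ and $q\in(1,2]$. The first
is the von Bahr--Esseen inequality \cite{BE},
\begin{equation}\label{eq:BE}
 \Big\|\sum_id_i\Big\|_q^q\le2\sum_i\|d_i\|_q^q .
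\end{equation}
The others follow from Burkholder's inequality
$\|\sum d_i\|_q\asymp\|(\sum|d_i|^2)^{1/2}\|_q$, which also holds for Hilbert space
valued martingales \cite{Bu}. For disjoint intervals $I_j$, the reverse Minkowski
inequality in $L^{q/2}$ gives
\begin{equation}\label{eq:cotype}
 \sum_j\Big\|\sum_{i\in I_j}d_i\Big\|_q^2\le C\Big\|\sum_id_i\Big\|_q^2 .
\end{equation}
If $(d'_j)$ is a second difference sequence, independent of $(d_i)$, and $g$ is
deterministic, then
\begin{equation}\label{eq:bilin}
 \Big\|\sum_{i,j}g(i,j)d_id'_j\Big\|_q\le
 C\sup|g|\,\Big\|\sum_id_i\Big\|_q\Big\|\sum_jd'_j\Big\|_q ,
\end{equation}
because Burkholder's inequality in $i$, and then in $j$, bounds the left side by
$C\|(\sum g(i,j)^2d_i^2d_j'^2)^{1/2}\|_q$. All three apply to reversed martingale
differences, such as $\xi_tW_{t,L}$.

Finally, $\bbE[(Z^\rc_t)^q]$ is supermultiplicative in $t$, and
$Z^\rc_t\ge K(t)\zeta_t$. Therefore
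\[
 \varphi(q,b):=\lim_{t\to\infty}\frac1t\log\bbE[(Z^\rc_t)^q]
 =\sup_{t\ge1}\frac1t\log\bbE[(Z^\rc_t)^q]\ge0 .
\]
Since $Z^\rc_t\le W_t$, this vanishes when $W$ is bounded in $L^q$. We define
\begin{equation}\label{eq:bstar}
 b_*:=\sup\{b:\ \varphi(p,b)=0\}.
\end{equation}
Then $b_*\ge b_2$, and $b_*<\infty$ because $\bbE[(Z_1^\rc)^p]\to\infty$ as
$b\to\infty$. By lower semicontinuity $\varphi(p,b_*)=0$. We shall see that
$b_*=\beta_c^2$.

\subsection{Stopping}

If $S$ is a stopping time with values in $[L-m,L]$, and $q\in[1,2]$, then
\begin{equation}\label{eq:restart}
 \bbE[M_L^q\,|\,\cF_S]\le C\,M_S^q\,\bbE[W_m^q].
\end{equation}
To see this, decompose according to the first renewal $j>S$. This writes $M_L/M_S$ as
a convex combination, with $\cF_S$-measurable coefficients, of $1$ and of the variables
$\zeta_jW_{j,L}/\bbE[\zeta_j|\cF_S]$. Jensen's inequality gives \eqref{eq:restart}.
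Stopping when the martingale reaches a level $x\ge2$, we obtain, for $1\le q\le q'\le2$,
\begin{align}
 \bbE[W_L^q]&\le\bbE[(W^*_L\wedge x)^q]+Cx^q\,\bbP(W^*_L\ge x)\,\bbE[W_L^q],
 \label{eq:stopW}\\
 \bbE|M_L-1|^{q'}&\le x^{q'-q}\,\bbE|M_L-1|^q+Cx^{q'}\bbP(M_L^*\ge x)\,\bbE[W_L^{q'}].
 \label{eq:stopM}
\end{align}
Our two basic quantities are
\[
 w(L):=\bbE[W_L^p],\qquad\chi(L):=\bbE|X_L|^p .
\]
Note that $w(L)\ge1$ is nondecreasing in $L$. Taking $x=2$, $q=1$, $q'=p$ in
\eqref{eq:stopM} and using Doob's inequality, we get
\begin{equation}\label{eq:seed}
 \chi(L)\le C\,w(L)\,\bbE|X_L| .
\end{equation}

\begin{lemma}\label{lem:nearby}
There is $c_1\in(0,\min\{\frac{p-1}2,\bar p-p\})$ such that, with $s:=c_1/w(L)$,
\[
 \bbE[W_L^{p+s}]\le Cw(L)\le C^2\,\bbE[W_L^{p-s}],\qquad
 \bbE|X_L|^{p+s}\le C\chi(L).
\]
\end{lemma}

\begin{proof}
Let $q\in\{p-s,p\}$. By Doob's inequality,
$\int_2^\infty x^{q-1}\bbP(M^*_L\ge x)\,\dd x\le C\bbE|M_L-1|^q$. So some
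$x\in[2,2e^{1/s}]$ satisfies $x^q\bbP(M^*_L\ge x)\le Cs\,\bbE|M_L-1|^q$. Since
$x^s\le2e$, \eqref{eq:stopM} gives, with $C$ independent of $c_1$,
\[
 \bbE|M_L-1|^{q+s}\le C\,\bbE|M_L-1|^q\,\big(1+s\,\bbE[W_L^{q+s}]\big).
\]
For $M=W$ and $q=p$ this yields $\bbE[W_L^{p+s}]\le Cw(L)+Cc_1\bbE[W_L^{p+s}]$, which is
the first claim if $c_1$ is small. The last factor in the display is then bounded for
both values of $q$, and the other two claims follow.
\end{proof}

\subsection{Convexity in the coupling}

For $b<b'$, the weights $\zeta_t$ at $b$ can be realized as conditional expectations of
those at $b'$. Partition functions are affine in each weight. Hence \emph{the
expectation of a convex function of $M_L$, or of $Z_t^\rc$, is nondecreasing in $b$}.
In particular $\varphi(p,b)=0$ if and only if $b\le b_*$. We need a second order
version of this fact. Let $\psi(x):=x^p\log(x^p)$.

\begin{lemma}\label{lem:convex}
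The functions $b\mapsto\log\bbE[M_L^q]$, for $q>1$, and $b\mapsto\bbE[\psi(1+M_L)]$ are
convex and nondecreasing on $[0,\infty)$.
\end{lemma}

\begin{proof}
Both $M_L$ and $1+M_L$ have the form $Y=\sum_{I\subset(0,L]}c_I\prod_{t\in I}\zeta_t$
with $c_I\ge0$. Give $I$ the law proportional to the summands. Let $\rho$ and $\Gamma$
be the mean vector and covariance matrix of $(\ind_{\{t\in I\}})_t$. With
$\partial_t:=\zeta_t\,\partial/\partial\zeta_t$, we have $\partial_tY=Y\rho_t$ and
$\partial_s\partial_tY=Y(\Gamma_{st}+\rho_s\rho_t)$. View the $\zeta_t$ as independent
geometric Brownian motions at time $b$. Then $Y$ and $\partial_tY$ are martingales in
$b$, and $Y,1/Y$ have all moments. For $f(x)=x^q$ or $f=\psi$, It\^o's formula applied
twice gives
\begin{align*}
 \frac{\dd}{\dd b}\bbE f(Y)&=\frac12\bbE\big[Y^2f''(Y)|\rho|^2\big],\\
 \frac{\dd^2}{\dd b^2}\bbE f(Y)&=\bbE\Big[Y^2\Big(\tfrac14(x^2f'')''(Y)\,|\rho|^4
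 +(xf'')'(Y)\,\rho\cdot\Gamma\rho+\tfrac12f''(Y)\sum_{s,t}\Gamma_{st}^2\Big)\Big].
\end{align*}
Since $\psi''(x)=px^{p-2}(p(p-1)\log x+2p-1)$, all terms are nonnegative for $f=\psi$
and $Y\ge1$. For $f(x)=x^q$ they are again nonnegative, and the first one is
$\bbE[Y^q(\frac12q(q-1)|\rho|^2)^2]$. Log-convexity follows by Cauchy--Schwarz.
\end{proof}

\subsection{Beyond the second moment threshold}

In this subsection constants are uniform for $b$ in compact subsets of $(b_2,\infty)$.
In this range the martingale cannot move much unless a single site carries a large weight.

\begin{lemma}\label{lem:loc}
Let $b>b_2$ and $\mu\in\{K,\mu_L\}$. For $q\in[1,\bar p]$ and $a\in(0,\infty]$,
\[
 \bbE\big[(|M_L-1|\wedge a)^q\big]\le C\,\bbE\big[(Z_L^*\wedge a)^q\big].
\]
\end{lemma}

\begin{proof}
Let $S\le L$ be an integer stopping time and $x>0$. Since $Z$ is predictable,
$T:=\min\{t\ge S:\ Z_{t+1}>x\text{ or }t=L\}$ is a stopping time. We claim that
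\begin{equation}\label{eq:Q}
 Q:=\bbE\Big[\sum_{S<t\le T}Z_t^2\,\Big|\,\cF_S\Big]\le Cx^2 .
\end{equation}
We may work on $\{T>S\}\in\cF_S$. By \eqref{eq:beta2} there are $k$ and $\eta>0$ with
$\sigma^2\sum_{j=1}^ku(j)^2\ge1+\eta$. For $t>S$, the event $\{t\le T+k\}$ is known at
time $(t-k-1)\vee S$, and it contains $\{t-j\le T\}$ for $j\le k$. The terms in
\eqref{eq:mild} are orthogonal, so
\[
 \bbE[Z_t^2\ind_{\{t\le T+k\}}|\cF_S]\ge
 \sigma^2\sum_{j=1}^ku(j)^2\,\bbE[Z_{t-j}^2\ind_{\{S<t-j\le T\}}|\cF_S].
\]
Summing over $t>S$ gives $\eta Q\le\bbE[\sum_{T<t\le T+k}Z_t^2|\cF_S]$. Now
$Z_t=\mu(t)+\sum_{s<t}Z_s\zeta_sK(t-s)$, with $K(n+1)\le CK(n)$ and
$\mu(n+1)\le C\mu(n)$. Thus $Z_{t+1}\le CZ_t(1+\zeta_t)$, and for any $A>0$
\[
 \eta Q\le C\,\bbE[Z_T^2(1+\zeta_T)^2|\cF_S]
 \le CA^2x^2+CQ\,\bbE[(1+\zeta_1)^2;\,1+\zeta_1>A].
\]
Taking $A$ large proves \eqref{eq:Q}.

Let $V^2:=\sum_{t\le L}Z_t^2$, $y>0$ and $\eps\in(0,1)$. Apply \eqref{eq:Q} with
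$x=\eps y$, at the first time the partial sums of $Z_t^2$ exceed $y^2$. This gives
\[
 \bbP(V>2y)\le\bbP(Z^*_L>\eps y)+C\eps^2\,\bbP(V>y).
\]
Integrating against $y^{q-1}\dd y$ on $(0,a)$, with $\eps$ small, we get
$\bbE[(V\wedge a)^q]\le C\bbE[(Z^*_L\wedge a)^q]$. Stopping $M$ one step before the same
time gives $\bbP(|M_L-1|>y)\le\bbP(V>y)+\sigma^2y^{-2}\bbE[(V\wedge y)^2]$. Since
$q\le\bar p<2$, one more integration concludes the proof.
\end{proof}

\begin{corollary}\label{cor:loc}
Let $b>b_2$.
\begin{itemize}
\item[(a)] If $1\le q'<q\le\bar p$ and $\varphi(q,b)\le1/L$, then
$\bbE[W_L^{q'}]\le C/(q-q')$.
\item[(b)] For all $y>0$, we have $y^p\,\bbP(|X_L|>y)\le C\chi(2L)/w(L)$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) Let $\pi:=\bbP(\max_{1\le t\le L}Z^\rc_t\ge x)$. Restarting $k$ times at the first
passage time shows that $\max_{t\le kL}Z^\rc_t\ge x^k$ with probability at least $\pi^k$.
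Hence $(\pi x^q)^k\le kLe^k$ for all $k$, so $\pi\le ex^{-q}$. Also
$\pi\ge\bbP(\zeta_1\ge1)\bbP(Z^*_L\ge x)$. Now apply Lemma~\ref{lem:loc}.

(b) Take $\mu=\mu_L$ and let $S$ be the first $t$ with $Z_t\ge y$. For $t\le L$,
$X_{2L}$ is an affine function of $\xi_t$ with slope
$\frac{m_L}{m_{2L}}Z_tW_{t,2L}\ge\frac12Z_tW_{t,2L}$. We integrate over $\xi_t$ on the
event $\{S=t\}\in\cF_{t-1}$, using $\|v+v'\xi_t\|_p\ge\frac12|v'|\|\xi_t\|_p$ for real
$v,v'$. Summing over $t\le L$ gives $\chi(2L)\ge c\,y^p\,\bbP(Z^*_L\ge y)\,w(L)$. Therefore
$\bbE[(Z^*_L\wedge y)^{\bar p}]\le Cy^{\bar p-p}\chi(2L)/w(L)$. Apply
Lemma~\ref{lem:loc} with $q=\bar p$ and $a=y$.
\end{proof}

\section{On the Critical Curve: Comparison with Moments}\label{sec:curve}

\subsection{Upper bound}

\begin{proposition}\label{pr:upper}
If $L$ is large enough and $\bbE[(Z^\rc_L)^p]\le L$, then
$h_c(\beta)\le CL^{-\alpha}\log L$. In particular, $h_c(\beta)=0$ for $b\le b_*$.
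\end{proposition}

\begin{proof}
Let $\ell:=\lfloor L/(2m_L)\rfloor\asymp L^\alpha$, and let $Z'$ be the contribution of
$\{\tau_\ell=L\}$ to $Z^\rc_L$. Since $\e[\tau_1\wedge L]=m_L$, we have
$\p(\tau_{\ell-1}<L)\ge\frac12$, and so $\bbE Z'\ge cL^{-2}$. By H\"older's inequality,
$\pi:=\bbP(Z'\ge\frac12\bbE Z')\ge L^{-C}$.

Cut $\N$ into blocks of length $L$. Call a block good if its index is even and this
event occurs in it. Let the renewal jump from the end of each good block to the start
of the next one, and cross each good block in exactly $\ell$ steps. The jumps have mean
length at most $2L/\pi$, and the weights at their landing points are independent of the
even blocks. The law of large numbers and Jensen's inequality give, for $h\ge0$,
\[
 \f(\beta,h)\ge\frac{\pi}{2L}\,(h\ell-C\log L).\qedhere
\]
\end{proof}

\subsection{Lower bound}

\begin{proposition}\label{pr:lower}
Let $\eps\in(0,1)$ and $q:=1+\eps\alpha/100$. If $m\ge m_0(\eps)$ and
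$\varphi(q,b)\ge1/m$, then $h_c(\beta)\ge m^{-\alpha-3\eps}$.
\end{proposition}

\begin{proof}
Put $m':=\lceil m^{1+\eps}\rceil$, $k:=\lceil m^{1+4\eps}\rceil$, $x:=k^5$ and
$\pi:=\bbP(W^*_{m'}\ge x)\le1/x$.

\step{1} We find an event that is rare, but becomes typical after size biasing.
Iterating \eqref{eq:restart} at multiples of $m'$ gives
$C\bbE[W_{m'}^q]\ge e^{m'/m}$, which is much larger than $x^q$. So \eqref{eq:stopW}
forces $\pi\ge cx^{-q}$.

For $m^{1+3\eps}\le j<k$, let $\cA_j$ be the event that $\{W^*_{m'}\ge x\}$ occurs in
the environment shifted by $t$, for some integer $0\le t\le j/2-m'$. Then
$\bbP(\cA_j)\le k^{-4}$. Let $\tilde\bbP$ have density $W_n$ on each $\cF_n$. It is
obtained by sampling $\tau$ and tilting the disorder by $\zeta_t$ at each $t\in\tau$.
Let $t_0:=0$, and let $t_{i+1}$ be the first renewal at or after $t_i+m'$. Under the
joint law the trials at the shifts $t_i$ are independent, with success probability
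$\bbE[W_{m'};W^*_{m'}\ge x]=x\pi\ge cm^{-\eps\alpha/4}$. For $v\ge2m'$,
\[
 \p(t_1>v)\le\sum_{i<m'}u(i)\,\p(\tau_1>v-m')\le C(m'/v)^\alpha .
\]
Consider $\ell:=\lceil m^{\eps\alpha/2}\rceil$ trials. On $\cA_j^\rc$ they all fail, or
one of the increments $t_{i+1}-t_i$ exceeds $j/(2\ell)$. Hence
\[
 \tilde\bbP(\cA_j^\rc)\le e^{-\ell x\pi}+C\ell(\ell m'/j)^\alpha\le Cm^{-\eps\alpha}.
\]
By \eqref{eq:cond}, $\bbE[Z^\rc_j;\cA_j^\rc]\le Cu(j)m^{-\eps\alpha}$.

\step{2} We sum the fractional moments at $h=0$. Let $\theta\in(\frac1{1+\alpha},1)$ and
$a_j:=\bbE[(Z^\rc_j)^\theta]\le u(j)^\theta$, with $a_0=1$. By Step 1 and H\"older's
inequality,
\[
 a_j\le Cu(j)^\theta\big(k^{-4(1-\theta)}+m^{-\eps\alpha\theta}\big)
 \qquad\text{for }m^{1+3\eps}\le j<k .
\]
Since $\sum_{i\ge k}K(i-j)^\theta\le C(k-j)^{1-\theta(1+\alpha)}$, it follows that
\[
 \rho:=\sum_{j<k\le i}a_jK(i-j)^\theta
 \le Ck^{2(1-\theta)}\big(m^{-\eps\alpha}+k^{-4(1-\theta)}+m^{-\eps\alpha\theta}\big).
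\]
The first term accounts for $j<m^{1+3\eps}$. Fix $\theta$ close enough to $1$ that
$\rho\le\frac12$ for large $m$. Decomposing at the excursion that reaches $[k,\infty)$,
we get $a_n\le\sum_{j<k\le i\le n}a_jK(i-j)^\theta a_{n-i}$ for $n\ge k$. Summing over
$n$ yields
\[
 \Sigma:=\sum_{n\ge0}a_n\le2\sum_{j<k}a_j\le Ck^{1-\theta(1-\alpha)} .
\]

\step{3} For $h>0$, write $e^{h\ind_{\{t\in\tau\}}}=1+(e^h-1)\ind_{\{t\in\tau\}}$ for
$0<t<N$ and expand. Each term is a product of independent constrained partition
functions at $h=0$. Thus
\[
 \sum_N\bbE[(Z^\rc_{N,\beta,h})^\theta]\le
 e^{h\theta}\sum_{l\ge0}(e^h-1)^{\theta l}\,\Sigma^{l+1}.
\]
If this is finite, then $\f(\beta,h)=0$ by Jensen's inequality. So
$h_c(\beta)\ge ck^{-(\alpha+1/\theta-1)}$. This exceeds $m^{-\alpha-3\eps}$ for $\theta$
close to $1$ and $m$ large.
\end{proof}

\section{On the Coarse Graining}\label{sec:cg}

Let $L\ge2$ be a power of two and $N\ge2$ an integer. Split $(0,NL]$ into the blocks
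$B_i:=((i-1)L,iL]$, and let $X^{(i)}$ be the copy of $X_L$ in $B_i$. Set
\[
 e_t:=\xi_tW_{t,NL},\qquad D_i:=\frac1{m_L}\sum_{t\in B_i}e_t,\qquad
 v_j:=\Big(\frac\kappa j\Big)^{1/p},\qquad A_i:=1+\sum_{j=i+1}^Nv_{j-i}D_j .
\]
The $D_i$ are reversed martingale differences, $\bbE[D_i|\cF_{iL}]=X^{(i)}$, and
\begin{equation}\label{eq:XNL}
 X_{NL}=\frac{m_L}{m_{NL}}\sum_{i=1}^ND_i .
\end{equation}
The variable $A_i$ depends only on the blocks after $B_i$. The next result says that
each block acts as a single site with weight $X^{(i)}$.

\begin{proposition}\label{pr:cg}
There are $c,C>0$ and a sequence $\eta_L\to0$, depending only on $K$, with the
following property. Let $q\in[p,\bar p]$ and $\rho:=\sum_{j\le N}j^{-q/p}$. If
$\rho\,\bbE|X_L|^q\le c$, then
\begin{gather}
 \|D_i\|_q\le C\|X_L\|_q,\qquad\|X_{NL}\|_q\le C\|X_L\|_q,\qquad
 \|W_{NL}\|_q\le C\|W_L\|_q,\label{eq:cg1}\\
 \|D_i-X^{(i)}A_i\|_q\le C\|X_L\|_q^2\,(1+\eta_L\rho)^{1/q},\label{eq:cg2}\\
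 \|W_{NL}-W_LA_1\|_q\le C\|W_L\|_q\|X_L\|_q\,(1+\eta_L\rho)^{1/q}.\label{eq:cg3}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Delta:=\|D_1\|_q$.

\step{1} Translating an interval $I$ to the left can only increase
$\|\sum_{t\in I}e_t\|_q$. Indeed, this amounts to moving the endpoint $NL$ to the right,
and Jensen's inequality applies. In particular $\|D_i\|_q\le\Delta$, and by \eqref{eq:BE}
\begin{equation}\label{eq:A}
 \|A_i-1\|_q\le C\rho^{1/q}\Delta .
\end{equation}
An interval $I\subset(L/2,NL]$ with $|I|\le L/2$ has $\lfloor L/(2|I|)\rfloor$ disjoint
translates in $(0,L/2]$. So \eqref{eq:cotype} gives
\begin{equation}\label{eq:edge}
 \Big\|\sum_{t\in I}e_t\Big\|_q\le C(|I|/L)^{1/2}\,m_L\Delta .
\end{equation}
By splitting $I$, this extends to $|I|\le2L$.

\step{2} We estimate the interaction across a cut. Let $k\in(L/2,L]$, and let
$(a_s)_{0\le s\le k}$ be martingale differences for $(\cF_s)$, with $a_0$ constant. Define
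\[
 G:=\sum_{s\le k<t\le NL}a_s\,u(t-s)\,e_t,\qquad
 \|a\|_*:=\sum_{\ell=1,2,4,\dots,2L}\Big(\frac\ell L\Big)^{\frac12-\frac1p}
 \Big\|\sum_{k-\ell<s\le k}a_s\Big\|_q .
\]
We claim that
\begin{equation}\label{eq:G}
 \Big\|G-(A_1-1)\sum_sa_s\Big\|_q\le C\|a\|_*\,\Delta\,(1+\eta_L\rho)^{1/q}.
\end{equation}
Consider first the terms with $t\le2L$, and group them according to
$t-s\in(\ell/2,\ell]$. In each group $s>k-\ell$, $t\le k+\ell$ and
$u(t-s)\le C\ell^{-1/p}$. By \eqref{eq:bilin} and \eqref{eq:edge}, these terms have total
norm at most $C\|a\|_*\Delta$. The same bound holds for $v_1D_2\sum_sa_s$. For $t\in B_j$
with $j\ge3$, \eqref{eq:u} gives
\[
 |m_Lu(t-s)-v_{j-1}|\le Cj^{-1/p}(\eta_L+1/j),\qquad\eta_L\to0 .
\]
By \eqref{eq:bilin}, the error made in $B_j$ has norm at most
$Cj^{-1/p}(\eta_L+1/j)\|a\|_*\Delta$. Given $\cF_k$, these errors are reversed
martingale differences in $j$. So \eqref{eq:BE} proves \eqref{eq:G}.

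\step{3} Take $k=L$, $a_0=0$, and let $a_s$ be the sum of the terms of \eqref{eq:X}
with $\max I=s$. Then $\sum_sa_s=X^{(1)}$ and $D_1=X^{(1)}+G$. By reflection, for
$\ell\le L$ the variable $\sum_{s>L-\ell}a_s$ has the law of
$m_L^{-1}\bbE[\sum_{L<t\le L+\ell}e_t|\cF_{2L}]$. Hence \eqref{eq:edge} gives
$\|a\|_*\le C\Delta\sum_\ell(\ell/L)^{1-1/p}\le C\Delta$, and
\begin{equation}\label{eq:D1}
 \|D_1-X^{(1)}A_1\|_q\le C\Delta^2(1+\eta_L\rho)^{1/q}.
\end{equation}
Let $y:=\rho^{1/q}\Delta$ and $z:=\rho^{1/q}\|X_L\|_q$. By \eqref{eq:A} and
\eqref{eq:D1}, $y\le z(1+Cy)+Cy^2$, with $C$ independent of $b$. If $z$ is small, this
forces $y\le2z$ or $y\ge1/(4C)$. Now $y$ is continuous in $b$ and vanishes at $b=0$,
while $z$ is nondecreasing in $b$. Therefore $y\le2z$. This proves the first bound in
\eqref{eq:cg1}, and the second follows from \eqref{eq:XNL} and \eqref{eq:BE}. We also
get \eqref{eq:cg2} for $i=1$. The case $1<i<N$ is the same with $N-i+1$ blocks, and
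$D_N=X^{(N)}$.

\step{4} Take $a_0=1$ and $a_s=W_s-W_{s-1}$, so that $W_{NL}=W_k+G$. Applying
\eqref{eq:cotype} to each residue class of $k$ modulo $\ell$, we see that the average of
$\|\sum_{k-\ell<s\le k}a_s\|_q$ over $k\in(L/2,L]$ is at most $C(\ell/L)^{1/2}\|W_L\|_q$.
So we can choose $k$ with $\|a\|_*\le C\|W_L\|_q$. Then \eqref{eq:G} bounds
$\|W_{NL}-W_kA_1\|_q$ by the right side of \eqref{eq:cg3}. The conditional expectation
of this difference given $\cF_L$ is $W_L-W_k$, which therefore obeys the same bound.
Since $A_1$ is independent of $\cF_L$ and $\|A_1\|_q\le C$, we obtain \eqref{eq:cg3}
and the last bound in \eqref{eq:cg1}.
\end{proof}

This gives two finite volume criteria.

\begin{corollary}\label{cor:crit}
There is $c_0>0$ such that the following holds for all powers of two $L'\ge L\ge2$.
\begin{itemize}
\item[(a)] If $\bbE|X_L|^{\bar p}<c_0$, then $b<b_*$.
\item[(b)] If $w(L)\chi(L)<c_0$, then $b<b_*$, and
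\[
 w(L')\le Cw(L),\qquad w(L')\chi(L')\le C\sqrt{w(L)\chi(L)} .
\]
\end{itemize}
\end{corollary}

\begin{proof}
In (a) take $q=\bar p$, so that $\rho\le C$. In (b) take $q=p+c_1/w$, with $w=w(L)$ and
$\chi=\chi(L)$. Then $\rho\le Cw$, and $\bbE|X_L|^q\le C\chi$ by Lemma~\ref{lem:nearby}.
In both cases \eqref{eq:cg1} holds for every $N$, so $\varphi(p,b)=0$. Both hypotheses
are open in $b$, hence $b<b_*$. In (b), \eqref{eq:cg1} and Lemma~\ref{lem:nearby} also
give $w(L')\le\bbE[W_{L'}^q]\le Cw$ and $\chi(L')\le C\chi^{p/q}$. Finally
$w\chi^{p/q}\le C(w\chi)^{p/q}$, because $w^{1/w}$ is bounded.
\end{proof}

We also need a bound in the other direction, which requires no smallness.

\begin{lemma}\label{lem:amp}
For $q\in(1,2)$ and $N\ge3$,
\[
 \bbE[W_{NL}^q]\ge c\,\bbE[W_L^q]\;\bbE\Big[\max_{3\le j\le N}|j^{-1/p}X^{(j)}|^q\Big].
\]
\end{lemma}

\begin{proof}
With $\mu=K$ we have $W_{NL}-W_L=\sum_{L<t\le NL}\bbE[Z_t|\cF_L]\,e_t$. By
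\eqref{eq:cond}, the coefficient of $e_t$ is at least $cW_Lj^{-1/p}/m_L$ for $t\in B_j$,
$j\ge3$. Burkholder's and Doob's inequalities, conditionally on $\cF_L$, give
\[
 2\|W_{NL}\|_q\ge c\|W_L\|_q\Big\|\sum_{j\ge3}j^{-1/p}D_j\Big\|_q
 \ge c\|W_L\|_q\|D^*\|_q,\qquad D^*:=\max_{j\ge3}|j^{-1/p}D_j| .
\]
Since $|j^{-1/p}X^{(j)}|\le\bbE[D^*|\cF_{jL}]$, Doob's inequality concludes the proof.
\end{proof}

\section{On the Power Law}\label{sec:power}

Let $\nu:=1-2\alpha$. Expanding $W_L$ in the variables $\xi_t$ gives
\[
 \bbE[W_L^2]\le e\sum_{l\ge0}\Big(\sigma^2\sum_{n\ge1}u(n)^2e^{-n/L}\Big)^l,
\]
and $\sum_nu(n)^2(1-e^{-n/L})\asymp L^{-\nu}$. By \eqref{eq:X},
$\bbE[X_L^2]\le CL^{-\nu}\bbE[W_L^2]$. Recalling \eqref{eq:beta2}, we get
\begin{equation}\label{eq:L2}
 \bbE[W_L^2]\le CL^\nu\ \ \text{ for }b\le b_2+cL^{-\nu},\qquad
 \bbE[X_L^2]\le\frac{C}{1+L^\nu(b_2-b)}\ \ \text{ for }b\le b_2 .
\end{equation}
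If $b_*=b_2$, then $\bbE|X_L|^{\bar p}\ge c_0$ at $b_2$, by Corollary~\ref{cor:crit}(a).
With \eqref{eq:L2} and H\"older's inequality, this shows that
\begin{equation}\label{eq:nondeg}
 b_*=b_2\quad\Longrightarrow\quad\bbE|X_L|\ge c\ \text{ at }b=b_2,
 \text{ for all powers of two }L .
\end{equation}

\subsection{The critical curve when $b_*=b_2$}\label{ss:power}

Let $b=b_2+\delta$. By \eqref{eq:L2}, Proposition~\ref{pr:upper} applies with
$L\asymp\delta^{-1/\nu}$. It gives $h_c\le C\delta^{\alpha/\nu}\log(1/\delta)$.

For the lower bound, fix $q\in(1,p)$ and let $f(b):=\log\bbE[(1+X_L)^q]$. By
\eqref{eq:nondeg} and strict convexity of $x^q$, we have $f(b_2)\ge c$. By
\eqref{eq:L2}, $f(b_2-AL^{-\nu})\le c/2$ for a large constant $A$. Since $f$ is convex,
\[
 f(b_2+\delta)\ge c'\delta L^\nu .
\]
On the other hand, decomposing $1+X_L$ according to the first and last renewals in
$(0,L]$ gives $f(b)\le C\log L+L\varphi(q,b)$. Choosing $L^\nu$ of the order of a large
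multiple of $\delta^{-1}\log(1/\delta)$, we obtain
\begin{equation}\label{eq:phi2}
 \varphi(q,b_2+\delta)\ge c\big(\delta/\log(1/\delta)\big)^{1/\nu}.
\end{equation}
Here $q$ can be arbitrarily close to $1$. So Proposition~\ref{pr:lower} gives
$h_c=\delta^{\alpha/\nu+o(1)}$.

\subsection{Cases in which $b_*>b_2$}\label{ss:cases}

Let $\alpha<\frac25$ and $b=b_2$. Pick $\gamma\in(\alpha/2,\nu)$ and set
$\delta:=L^{-\gamma}$. Under $\p_{\mu_L}$, erase each point of $\tau$ independently with
probability $\delta$, and let $1+X'_L$ be the partition function of the thinned set.
Then $X'_L$ is given by \eqref{eq:X} with $(1-\delta)\xi_t$ in place of $\xi_t$. So
\eqref{eq:L2} gives $\bbE[(X'_L)^2]\le C/(\delta L^\nu)\to0$.

The thinned renewal has gap law $K'=(1-\delta)\sum_{k\ge1}\delta^{k-1}K^{*k}$. Since
$K*K\le CK$, we have $|K'/K-1|\le C\delta$. By Pinsker's inequality, the laws of the
first $\ell:=\lceil L^\alpha\log L\rceil$ gaps of the two processes are at total
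variation distance $O(\delta\sqrt\ell)\to0$. With probability tending to one, one of
these gaps exceeds $L$ and the first point is not erased. So the laws of the two traces
on $(0,L]$ are at vanishing distance. Each weight $\prod_t\zeta_t$ has mean one, hence
$\bbE|X_L-X'_L|\to0$. Thus $\bbE|X_L|\to0$, and $b_*>b_2$ by \eqref{eq:nondeg}.

Now let $\alpha<\frac12$ be arbitrary, and keep each point of $\tau\cap\N$ with a small
probability $\eps$. The new renewal has mass function $\eps u$, and its gap law is
asymptotic to $K/\eps$ \cite[Theorem A.4]{G}, so it satisfies \eqref{eq:ass}. At its
own $b_2$ we have $e^b\asymp\eps^{-2}$. For $q=\bar p$, \eqref{eq:BE} applied to
$W_L-1=\sum_t\eps u(t)\xi_tW_{t,L}$ gives
\[
 \bbE|W_L-1|^q\le C\eps^qe^{q(q-1)b/2}\,\bbE[W_L^q]\le C\eps^{q(2-q)}\,\bbE[W_L^q]
 \qquad\text{for }b\le b_2+1 .
\]
For small $\eps$, $W$ is thus bounded in $L^q$ in this range, and again $b_*>b_2$.

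\section{On the Essential Singularity: The Flow}\label{sec:flow}

From now on $b_*>b_2$, and $b$ ranges over a fixed interval
$\cI:=[b_*-\delta_0,b_*+\delta_0]\subset(b_2,\infty)$. Define
\[
 H(L):=\bbE[\psi(2+X_L)]-\psi(2),\qquad J(L):=2\kappa H(L)-1 .
\]
By Lemma~\ref{lem:convex}, $J(L)$ is convex and nondecreasing in $b\ge0$. It equals $-1$
at $b=0$. We write $w_n,\chi_n,J_n$ for the values at $L=2^n$.

For computations it is easier to use
\[
 \Phi(x):=|x|^p\lambda(x),\qquad\lambda(x):=\log(e+|x|^p).
\]
For $x\ge-1$ we have $\psi(2+x)-\psi(2)-\psi'(2)x=\Phi(x)+O(|x|^p)$. Therefore
\begin{equation}\label{eq:HPhi}
 H(L)=\bbE[\Phi(X_L)]+O(\chi(L)).
\end{equation}

\begin{lemma}\label{lem:H}
We have $H\le Cw\chi$. If $w$ is large and $w^{-2}\le\chi\le w^{-1/2}$, then also
$H\ge cw\chi$.
\end{lemma}

\begin{proof}
The first bound follows from $\Phi(x)\le C(|x|^p+s^{-1}|x|^{p+s})$ and
Lemma~\ref{lem:nearby}. If $\chi$ is small, then $\chi(2L)\le C\chi$ by \eqref{eq:cg1}.
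Integrating Corollary~\ref{cor:loc}(b) from $w^{-3}$ to $y\ge1$, we get
\begin{equation}\label{eq:spread}
 \bbE[|X_L|^p;\,|X_L|\le y]\le w^{-3}+C\,\frac\chi w\,\log(w^3y).
\end{equation}
For $y=e^{cw}$ with $c$ small, this is at most $\chi/2$. The second bound follows.
\end{proof}

\begin{proposition}\label{pr:step}
Fix $\Lambda>1$, and let $\eps>0$ be small enough. Suppose that $w=w(L)$ exceeds a
constant $w_0(\Lambda,\eps)$, that $\Lambda^{-1}\le w\chi\le\Lambda$, and that $N\ge2$
satisfies $r:=\log N\le\eps w$. Then $\chi(NL)\le C\chi$, and
\[
 w(NL)=w\,\big(1+\kappa r\chi+O(\eps^{3/2})\big),\qquad
 J(NL)=J(L)\,(1+2\kappa r\chi)+O(\eps^{3/2}).
\]
The constants depend on $\Lambda$ but not on $\eps$.
\end{proposition}

\begin{proof}
Below $o(1)$ refers to $w\to\infty$ at fixed $\eps$. This forces $L\to\infty$, and such
terms can be absorbed in $O(\eps^2)$. We write $X=X_L$, $H=H(L)$ and $s=c_1/w$. Note
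that $H\le C$.

\step{1} We collect some bounds. For $q\in\{p,p+s\}$, Lemma~\ref{lem:nearby} gives
$\bbE|X|^q\le C/w$. Since $\rho\le Cr$, Proposition~\ref{pr:cg} applies. It gives
$\chi(NL)\le C\chi$ and, together with \eqref{eq:A},
\begin{equation}\label{eq:apriori}
 \bbE|A_i-1|^q\le C\eps,\qquad\bbE|D_i-X^{(i)}A_i|^q=o(1/w),\qquad
 \bbE|D_i-X^{(i)}|^q\le C\eps/w .
\end{equation}
In particular $\bbE[\Phi(A_i)]\le C\eps w$, because $\Phi(1+x)=\Phi(x)+O(1+|x|^p)$. With
$y:=N^{1/p}w^{2/(p-1)}$, \eqref{eq:spread} gives
\begin{equation}\label{eq:small}
 \bbE[|X|^p;\,|X|\le y]\le C\eps/w .
\end{equation}
Next, $|\Phi'(x)|\le C(|x|^{p-1}+w|x|^{p+s-1})$. Suppose that
$\bbE|U|^q,\bbE|U'|^q\le Ca$ and $\bbE|U-U'|^q\le C\theta a$ for both values of $q$,
where $\theta\le1$. Then H\"older's inequality gives
\begin{equation}\label{eq:pert}
 |\bbE[\Phi(U)]-\bbE[\Phi(U')]|\le Cwa\sqrt\theta .
\end{equation}

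\step{2} We show that a single term dominates each of the sums we need. Consider
$U=U_0+\sum_j\gamma_jX^{(j)}Q_j$ in one of two cases:
\[
 \text{(a)}\ \ U_0=1,\ \gamma_j=v_{j-i},\ Q_j=1\ \ (i<j\le N);\qquad
 \text{(b)}\ \ U_0=0,\ \gamma_j=N^{-1/p},\ Q_j=A_j\ \ (j\le N).
\]
We claim that
\begin{align}
 \bbE|U|^p&=U_0+\sum_j\gamma_j^p\big(\chi\,\bbE|Q_j|^p+O(\eps/w)\big),\label{eq:one1}\\
 \bbE[\Phi(U)]&=\Phi(U_0)+\sum_j\gamma_j^p\Big((H+\chi\log\gamma_j^p)\,\bbE|Q_j|^p
 +\chi\,\bbE[\Phi(Q_j)]+O(\eps^2)\Big).\label{eq:one2}
\end{align}

Let $f$ be $|x|^p$ or $\Phi$. Then $|f'(x)|\le Cf(x)/|x|$ and $|f''(x)|\le Cf(x)/x^2$.
Moreover $f(x)/|x|^p$ is nondecreasing in $|x|$, and $f(x)/x^2$ is decreasing up to a
constant factor. Taylor's formula, at $d$ if $|S|\le|d|/2$ and at $S$ if $|S|\ge2|d|$,
gives
\begin{equation}\label{eq:taylor}
 |f(S+d)-f(S)-f'(S)d-f(d)|\le Cf(d)\,\big(1\wedge|S/d|\big)^{p-1}.
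\end{equation}
In the remaining range the bound is immediate.

Add the terms of $U$ in decreasing order of $j$. Let $d=\gamma XQ$ be one term and $S$
the preceding partial sum. Then $X$ is centered and independent of $(Q,S)$, so
$\bbE[f'(S)d]=0$. Also $\|S\|_p\le C$ by \eqref{eq:BE}, $cN^{-1/p}\le\gamma\le C$, and
$\lambda(d)\le C(\lambda(X)+\lambda(Q))$. We bound the mean of the right side of
\eqref{eq:taylor}.
\begin{itemize}
\item On $\{|X|\le y\}$ we have $\lambda(X)\le C\eps w$. By \eqref{eq:small}, the
contribution is $O(\gamma^p\eps/w)$ for $|x|^p$, and $O(\gamma^p\eps^2)$ for $\Phi$.
\item On $\{|X|>y\}$ we have $|d|^p|S/d|^{p-1}\le C\gamma^pw^{-2}|X|^p|Q||S|^{p-1}$.
Since $\|Q\|_{p+s}\le C$, we have $\|Q\lambda(Q)\|_p\le Cw$. By H\"older's inequality,
the contribution is $O(\gamma^pw^{-3})$ for $|x|^p$, and $O(\gamma^p/w)$ for $\Phi$.
\end{itemize}
This proves \eqref{eq:one1}. For \eqref{eq:one2} it remains to compute
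$\bbE[\Phi(d)]=\gamma^p\bbE[|X|^p|Q|^p\lambda(d)]$. We replace $\lambda(d)$ by
$\lambda(X)+\log\gamma^p+\lambda(Q)$. On $\{|X|>y\}$ the difference is
$O(1+\log_+(1/|Q|))$, which costs $O(\gamma^p\chi)$. On $\{|X|\le y\}$ it is
$O(\eps w+\lambda(Q))$, which costs $O(\gamma^p\eps^2)$ by \eqref{eq:small}. With
\eqref{eq:HPhi}, we obtain \eqref{eq:one2}.

\step{3} We compute the moments of $A_i$. Let $U$ be as in case (a), and
$r_i:=\log(N-i+1)$. Then $\sum_j\gamma_j^p=\kappa r_i+O(1)$ and
$\chi\log\gamma_j^p=O(\eps)$. So Step 2 gives
\[
 \bbE|U|^p=1+\kappa r_i\chi+O(\eps^2),\qquad
 \chi\,\bbE[\Phi(U)]=\kappa r_i\chi H+O(\eps^2).
\]
By \eqref{eq:apriori} and \eqref{eq:BE}, the centered variables $A_i-1$ and $U-1$ have
$q$-th moments $O(\eps)$, and their difference has $q$-th moment $O(\eps^2)$. The
function $|1+x|^p-px$ has derivative $O(|x|^{p-1})$. Hence
$\bbE|A_i|^p-\bbE|U|^p=O(\eps^{1+1/p})$ by H\"older's inequality. Applying
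\eqref{eq:pert} to the same two variables gives
$\bbE[\Phi(A_i)]-\bbE[\Phi(U)]=O(1+w\eps^{3/2})$. Therefore
\begin{equation}\label{eq:Amom}
 \bbE|A_i|^p=1+\kappa r_i\chi+O(\eps^{3/2}),\qquad
 \chi\,\bbE[\Phi(A_i)]=\kappa r_i\chi H+O(\eps^{3/2}).
\end{equation}

\step{4} By \eqref{eq:cg3} and independence, $w(NL)=w\,(\bbE|A_1|^p+o(1))$. This is the
first equation. For the second, let $U$ be as in case (b). By \eqref{eq:XNL},
\eqref{eq:u}, \eqref{eq:apriori} and \eqref{eq:BE}, we have $\bbE|U|^q\le C/w$ and
$\bbE|X_{NL}-U|^q=o(1/w)$. So $H(NL)=\bbE[\Phi(U)]+o(1)$ by \eqref{eq:pert} and
\eqref{eq:HPhi}. The average of the $r_i$ is $r+O(1)$. Inserting \eqref{eq:Amom} into
\eqref{eq:one2}, we find
\[
 H(NL)=H-r\chi+2\kappa r\chi H+O(\eps^{3/2})=H+r\chi J(L)+O(\eps^{3/2}).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:flow}
Fix $\Lambda>1$ and $\eta>0$. Suppose that $w_n$ is large enough, depending on $\Lambda$
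and $\eta$. Let $n'>n$, and suppose that $\Lambda^{-1}\le w_m\chi_m\le\Lambda$ for
$n\le m<n'$. Then
\[
 \Big|\frac{J_{n'}}{w_{n'}^2}-\frac{J_n}{w_n^2}\Big|\le\frac\eta{w_n^2},\qquad
 w_{n'}\asymp w_n+n'-n,\qquad w_{n'}\chi_{n'}\le C,
\]
with constants that depend on $\Lambda$ but not on $\eta$.
\end{corollary}

\begin{proof}
Go from $n$ to $n'$ by steps $m\mapsto m+\lfloor\eps w_m\rfloor$, the last one possibly
shorter. By Proposition~\ref{pr:step}, for small $\eps$ each full step increases $w_m$
by an amount of order $\eps w_m$. This gives the last two claims. Since $J_m$ is bounded,
each step changes $J/w^2$ by $O(\eps^{3/2}/w_m^2)$. These errors sum to
$O(\eps^{1/2}/w_n^2)$. Now choose $\eps$ small.
\end{proof}

\section{On the Essential Singularity: Upper and Lower Bounds}\label{sec:end}

\subsection{The model at the threshold}

\begin{proposition}\label{pr:crit}
At $b=b_*$ we have $w_n\asymp n$, $\chi_n\asymp1/n$ and $J_n\to0$.
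\end{proposition}

\begin{proof}
By Corollary~\ref{cor:crit}(b), $w_n\chi_n\ge c_0$ for all $n$. If $w_n$ were bounded,
then $W$ would be bounded in $L^q$ for some $q>p$, by Lemma~\ref{lem:nearby}. By
\eqref{eq:X} and \eqref{eq:BE} we would have $\bbE|X_L|^q\le CL^{1-q/p}\to0$, a
contradiction. Hence $w_n\to\infty$.

We now show that $w_n\chi_n\le C$. Let $L=2^n$, $s=c_1/w_n$ and $q=p-s$. Since
$\varphi(p,b_*)=0$, Corollary~\ref{cor:loc}(a) and Lemma~\ref{lem:nearby} give
$\sup_N\bbE[W_{NL}^q]\le C/s\le C\bbE[W_L^q]$. By Lemma~\ref{lem:amp}, the independent
variables $U_j:=|j^{-1/p}X^{(j)}|^q$, $j\ge3$, satisfy $\bbE[\sup_jU_j]\le C'$. With
probability at least $\frac12$ none of them exceeds $2C'$. Restricting to the event that
exactly one does, we get $\sum_j\bbE[U_j;U_j>2C']\le2C'$. Consequently
\[
 \bbE\Big[|X_L|^{p-s}\sum_{3\le j<c|X_L|^p}j^{-1+s/p}\Big]\le C .
\]
For $|X_L|$ large, keep only the terms with $j\ge c|X_L|^p/\min\{|X_L|,e^{1/s}\}$, for
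which $j^{s/p}\ge c|X_L|^s$. This gives
\[
 \bbE\big[|X_L|^p\min\{\log_+|X_L|,\,w_n\}\big]\le C .
\]
In particular $\chi_n$ is bounded. For $0<A\le w_n$, the part of $\chi_n$ coming from
$|X_L|\notin[e^{-A},e^A]$ is at most $C/A$. We bound the rest by
Corollary~\ref{cor:loc}(b), and get
\[
 \chi_n\le\frac CA+\frac{CA}{w_n}\,\chi_{n+1}.
\]
The choice $A=w_n/(2C)$ gives $\chi_n\le\frac12\chi_{n+1}+2C^2/w_n$. Since $\chi_n$ is
bounded and $w_n$ is nondecreasing, iteration yields $\chi_n\le4C^2/w_n$.

Corollary~\ref{cor:flow} now applies for all large $n$ and all $n'>n$. It gives
$w_n\asymp n$. Letting $n'\to\infty$, with $J_{n'}$ bounded, it also gives
$|J_n|\le\eta$ for large $n$.
\end{proof}

\subsection{The critical window}

Let $w_\infty:=\sup_nw_n$. We now display the dependence on $b$.

\begin{proposition}\label{pr:window}
For every $\eps\in(0,\frac12)$ there is $C_\eps$ such that, for large $n$ and small
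$\delta>0$,
\begin{equation}\label{eq:window}
 w_n(b_*+n^{-2-\eps})\le C_\eps n,\qquad
 w_\infty(b_*-\delta)\le\delta^{-\frac12-\eps}.
\end{equation}
\end{proposition}

\begin{proof}
Let $R$ be a large integer. The constants $\Lambda_0,c_2,c_3,C_2$ below do not depend on
$R$, and $n$ is large depending on $R$.

\step{1} Let $b\ge b_*$. By monotonicity, $w_m\ge cm$ and $w_m\chi_m\ge c_0$. By
Lemma~\ref{lem:H}, we can fix $\Lambda_0>\sup_mw_m(b_*)\chi_m(b_*)$ such that, for large
$m$, the conditions $J_m\le\frac12$ and $\chi_m\le w_m^{-1/2}$ imply
$w_m\chi_m\le\Lambda_0$. We claim that, for a small $c_2>0$,
\begin{equation}\label{eq:right}
 w_n\chi_n\le\Lambda_0,\ \ J_n\le c_2R^{-2}\quad\Longrightarrow\quad
 w_m\chi_m\le\Lambda_0,\ \ J_m\le\tfrac12\quad\text{for }n\le m\le Rn .
\end{equation}
Suppose that the conclusion holds before $m$, and apply Corollary~\ref{cor:flow} with
$\eta=c_2R^{-2}$. It gives $w_m\le CRw_n$, and hence
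$J_m\le C^2R^2\cdot2c_2R^{-2}\le\frac12$. It also gives $\chi_m\le C/w_m$, so
$w_m\chi_m\le\Lambda_0$. This proves \eqref{eq:right}.

\step{2} Say that $(n,\delta)$ is good if $w_n\chi_n\le\Lambda_0$ and $J_n\le\frac12$
at $b_*+\delta\in\cI$. Let $\theta:=c_2R^{-2}$. If $(n,\delta)$ is good, convexity and
Proposition~\ref{pr:crit} give
\[
 J_n(b_*+\theta\delta)\le\tfrac12\theta+|J_n(b_*)|\le\theta .
\]
So $(Rn,\theta\delta)$ is good, by \eqref{eq:right} and monotonicity. By continuity in
$b$, for a large $n_0$ some pair $(n_0,\delta_1)$ with $\delta_1>0$ is good. Hence all
pairs $(R^kn_0,\theta^k\delta_1)$ are good. For a good pair,
$w_n\le\Lambda_0/\chi_n(b_*)\le Cn$. Since $\log(1/\theta)/\log R\to2$ as $R\to\infty$,
and $w_n(b)$ is nondecreasing in $n$ and $b$, the first bound in \eqref{eq:window} follows.

\step{3} Let $b\le b_*$, so that $w_m\le Cm$ and $\chi_m\le C/m$. By
Corollary~\ref{cor:crit}(b) and Lemma~\ref{lem:H}, there is $c_3>0$ such that
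$w_m\chi_m\le c_3$ implies $w_\infty\le Cm$ and $J_{m'}\le-\frac12$ for all $m'\ge m$.
We claim that, for a large $C_2$,
\begin{equation}\label{eq:left}
 J_n\le-C_2R^{-2}\quad\Longrightarrow\quad w_\infty\le CRn,\qquad J_{Rn}\le-\tfrac12 .
\end{equation}
Otherwise $w_m\chi_m>c_3$, and hence $w_m\asymp m$, for all $m\in[n,Rn]$.
Corollary~\ref{cor:flow} with $\eta=\frac12C_2R^{-2}$ then gives $J_{Rn}\le-cC_2$. For
large $C_2$ this contradicts $J\ge-1$.

\step{4} Convexity on $[0,b_*]$, with $J_n(0)=-1$ and $J_n(b_*)\to0$, gives
$\limsup_nJ_n(b_*-\delta_0)<0$. By \eqref{eq:left} there are thus arbitrarily large $n_0$
with $J_{n_0}(b_*-\delta_0)\le-\frac12$. Now let $\theta:=4C_2R^{-2}<1$. If
$J_n(b_*-\delta)\le-\frac12$, convexity gives
\[
 J_n(b_*-\theta\delta)\le-\tfrac12\theta+|J_n(b_*)|\le-C_2R^{-2}.
\]
Iterating \eqref{eq:left}, we get $w_\infty(b_*-\theta^k\delta_0)\le CR^kn_0$ for all
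$k\ge1$. For large $R$ this gives the second bound in \eqref{eq:window}.
\end{proof}

\subsection{Upper bound on the critical curve}

By \eqref{eq:window}, Proposition~\ref{pr:upper} applies with $L=2^n$ whenever
$b\le b_*+n^{-2-\eps}$. It gives $h_c\le Cn2^{-\alpha n}$. Since $\eps$ is arbitrary,
\begin{equation}\label{eq:hup}
 h_c\le\exp(-\delta^{-1/2+o(1)})\qquad\text{at }b=b_*+\delta .
\end{equation}

\subsection{Lower bound on the critical curve}

Fix $\eps\in(0,\frac12)$. Let $n$ be large, $L=2^n$ and $b:=b_*+n^{-2+2\eps}$.

\step{1} We show that at $b$ the tail of $W$ is much heavier than $y^{-p}$. Let
$s:=c_1/w_n(b_*)\asymp1/n$, and consider $\bbE[W_L^{p-s}]$ as a function of the coupling.
At $b_*$ it is at least $cn$, by Lemma~\ref{lem:nearby}. At $b_*-n^{-2+\eps}$ it is at
most $w_\infty\le n^{1-\eps/2+o(1)}$, by Proposition~\ref{pr:window}. So its logarithm
increases by at least $1$ between these points. By log-convexity, at $b$ we have
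\[
 \bbE[W_L^{p-s}]\ge\exp(n^\eps).
\]
Apply \eqref{eq:stopW} with $x:=\exp(n^{1+\eps})$. Either
$x^{p-s}\bbP(W^*_L\ge x)\ge c$, or $\bbE[(W^*_L\wedge x)^{p-s}]\ge\frac12\exp(n^\eps)$.
In both cases there is $y\in[1,x]$ with
\begin{equation}\label{eq:heavy}
 y^p\,\bbP(W^*_L\ge y)\ge\exp(cn^\eps).
\end{equation}

\step{2} We transfer this to a block. By \eqref{eq:seed} and Proposition~\ref{pr:crit},
$\bbE|X_L|\ge cn^{-2}$ at $b_*$, and hence also at $b$. Since $X_L\ge-1$ is centered,
$\bbE|X_L|\le2\bbE[|X_L|\wedge1]$. Lemma~\ref{lem:loc} with $q=a=1$ therefore gives
$\bbP(Z^*_L\ge cn^{-2})\ge cn^{-2}$ for $\mu=\mu_L$. The same holds for $\mu=\mu_{2L}$,
which changes $Z_L^*$ by a factor of at most $2$.

Take $\mu=\mu_{2L}$, and let $S$ be the first time with $Z_S\ge cn^{-2}$. We have
$M_t\ge Z_S\zeta_SW_{S,t}$ for $t\ge S$. Requiring $S\le L$ and $\zeta_S\ge1$, and using
\eqref{eq:heavy} after time $S$, we find that $z:=cn^{-2}y$ satisfies
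\[
 \bbP(M^*_{2L}\ge z)\ge Gz^{-p},\qquad G:=\exp(c'n^\eps).
\]
In particular $G\le z^p\le x^p$.

\step{3} Consider $N:=2+\lceil z^p/G\rceil$ blocks of length $2L$. With probability at
least $\frac12$, the martingale of one of the blocks $j\ge3$ reaches $z$. If we run
these independent martingales simultaneously, their largest distance from $1$ is a
submartingale. For fixed $q'\in(1,p)$, Doob's inequality and Lemma~\ref{lem:amp} give
\[
 \|W_{2NL}\|_{q'}\ge cN^{-1/p}(z-1)\ge cG^{1/p}\longrightarrow\infty .
\]
For fixed $q\in(q',p)$ and large $n$, Corollary~\ref{cor:loc}(a) then forces
\begin{equation}\label{eq:phi1}
 \varphi(q,b_*+n^{-2+2\eps})\ge\frac1{2NL}\ge\exp(-Cn^{1+\eps}).
\end{equation}
This holds for every $q\in(1,p)$. By Proposition~\ref{pr:lower} and monotonicity of
$\varphi$, since $\eps$ is arbitrary,
\begin{equation}\label{eq:hlow}
 h_c\ge\exp(-\delta^{-1/2+o(1)})\qquad\text{at }b=b_*+\delta .
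\end{equation}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{pr:upper}, $h_c=0$ for $b\le b_*$. For $b>b_*$ and $q\in(1,p)$ we
have $\varphi(q,b)>0$, by monotonicity together with \eqref{eq:phi2} if $b_*=b_2$, and
with \eqref{eq:phi1} if $b_*>b_2$. So $h_c>0$ there, by Proposition~\ref{pr:lower}.
Hence $\beta_c^2=b_*\ge b_2$, and $\delta=\beta^2-\beta_c^2\asymp\beta-\beta_c$.
Relation \eqref{eq:KT} follows from \eqref{eq:hup} and \eqref{eq:hlow}. Relation
\eqref{eq:power} was proved in Section~\ref{ss:power}, and the last assertion in
Section~\ref{ss:cases}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mom}]
The claims at $\beta_c$ follow from Corollary~\ref{cor:loc}(a) and
Proposition~\ref{pr:crit}. At $b=b_*-\delta$, Lemma~\ref{lem:nearby} gives
$p^*-p\ge c_1/w_\infty$, and Corollary~\ref{cor:loc}(a) gives
$(p^*\wedge\bar p)-p\le C/w_\infty$. It remains to show that
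$w_\infty(b_*-\delta)=\delta^{-1/2+o(1)}$. The upper bound is in \eqref{eq:window}. For
the lower bound, let $n:=\lfloor\delta^{-1/(2+\eps)}\rfloor$. By log-convexity and
\eqref{eq:window},
\[
 w_\infty(b_*-\delta)\ge\frac{w_n(b_*)^2}{w_n(b_*+\delta)}\ge c_\eps n .\qedhere
\]
\end{proof}

\end{document}
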